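\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\ED}{\operatorname{ED}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}

\title{Approximate Trace Reconstruction via Short Worst-Case Strings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of recovering a uniformly random string $s\in\{0,1\}^n$,
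up to edit distance $\epsilon n$, from traces of an insertion-deletion channel
with rate $p$. For every $p<1$, we give an algorithm that uses
$\exp((\log\log(1/\epsilon))^{2+o(1)})$ traces and runs in time
$\tilde O(n)\cdot\poly(1/\epsilon)$. The previous bound was
$\exp(O(\log^{1/3}(1/\epsilon)))$, for deletions only. With just three traces
and small $p$ we obtain error $O(p^2n)$. This removes a logarithmic factor from
a theorem of Chakraborty, Das and Krauthgamer, and the two results together
prove a strong form of their conjecture.

Technically, we show that the problem is equivalent, up to polynomial factors
in the number of traces, to exact reconstruction of worst-case strings of
length $\Theta(\log(1/\epsilon))$. We then prove that
$\exp((\log n)^{2+o(1)})$ traces determine every string of length $n$. The best
previous exponent was $3+o(1)$, again for deletions only.
\end{abstract}

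\section{Introduction}

\paragraph{Trace Reconstruction.}
An unknown binary string $s$ of length $n$ is sent repeatedly through a noisy
channel, and we wish to recover it from the independent outputs, called
\emph{traces}. We work with the \emph{insertion-deletion channel}
$R=R_{\delta,\iota}$. In each step it deletes the current symbol with
probability $\delta$, outputs a uniformly random symbol without advancing with
probability $\iota$, and otherwise copies the current symbol. Its \emph{rate}
is $p=\delta+\iota$. The deletion channel is the case $\iota=0$.

For a uniformly random $s$, exact recovery needs a number of traces that grows
with $n$, but recovery up to small edit distance does not. For
$\delta=\iota=p/2$ and small $p$, Chakraborty, Das and Krauthgamer~\cite{CDK}
showed that three traces give edit error $O(p^2\log(1/p)n)$ in near-linear
time. They conjectured that $\poly(1/\epsilon)$ traces give error
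$O(\epsilon pn)$ \cite[Conjecture~1]{CDK}. For the deletion channel, Chase and
Peres~\cite{CP} reached error $\epsilon n$ with
$\exp(O(\log^{1/3}(1/\epsilon)))$ traces. Our main result is that a number of
traces quasipolynomial in $\log(1/\epsilon)$ is enough, with or without
insertions.

\begin{theorem}\label{thm:main}
For every $p_0<1$ and $\eta>0$ there are a constant $C$ and an algorithm with
the following guarantee. Given $n\ge C$, $\epsilon\in(0,1/100]$, the parameters
of a channel of rate $p\le p_0$, and
\[
 \big\lceil\exp\big(C(\ln\ln(1/\epsilon))^{2+\eta}\big)\big\rceil
\]
traces of a uniformly random $s\in\{0,1\}^n$, it outputs in time
$\tilde O(n)\cdot\poly(1/\epsilon)$ a string $\hat s$ with
$\Pr[\ED(s,\hat s)\le\epsilon n]\ge1-n^{-1}$. The algorithm is deterministic if
$\epsilon\ge n^{-1/5}$.
\end{theorem}

Taking $\epsilon=1/(2n)$, a random string can be recovered \emph{exactly}, in
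polynomial time, from $\exp((\log\log n)^{2+o(1)})$ traces. The best earlier
bound that we know of is $\exp(\tilde O(\log^{1/5}n))$~\cite{Rub}. At the other
extreme of three traces, we reach the order of error that~\cite{CDK} identify
as optimal.

\begin{theorem}\label{thm:three}
There are constants $c_0,C>0$ and a deterministic algorithm that, given the
parameters of a channel of rate $p\in(0,c_0]$, a length $n\ge p^{-C}$, and three
traces of a uniformly random $s\in\{0,1\}^n$, outputs in time $\tilde O(n)$ a
string $\hat s$ with $\Pr[\ED(s,\hat s)\le Cp^2n]\ge1-n^{-1}$.
\end{theorem}

These theorems prove the conjecture of~\cite{CDK} for large $n$, with
$\exp((\log\log(1/\epsilon))^{2+o(1)})$ traces, uniformly in $p\le c_0$. If
$\epsilon\ge p$, use Theorem~\ref{thm:three}. Otherwise use
Theorem~\ref{thm:main} with accuracy $\epsilon^2\le\epsilon p$.

\paragraph{Worst-Case Strings.}
A random string contains every pattern of length $\frac12\log_2(1/\epsilon)$
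with frequency far above $\epsilon$. An accurate algorithm therefore has to cope
with the hardest strings of that length. Their difficulty is measured by
\[
 d(n):=\min\{\TV(R(v),R(v')) : v\ne v',\ |v|,|v'|\le n\},
\]
where $R(v)$ is the law of a trace of $v$ and $\TV$ is total variation distance.

\begin{theorem}\label{thm:worst}
For every $p_0<1$ and $\eta>0$ there is $C$ such that
$d(n)\ge\exp(-C(\ln n)^{2+\eta})$ for all $n\ge2$ and all channels of rate
$p\le p_0$.
\end{theorem}

By testing every pair of candidates, $O(n/d(n)^2)$ traces recover any string of
length $n$. Hence $\exp((\log n)^{2+o(1)})$ traces suffice for worst-case trace
reconstruction. Our last result says that short worst-case strings are the
\emph{only} obstacle to approximate reconstruction.

\begin{theorem}\label{thm:equiv}
Let $p\le p_0<1$.
\begin{enumerate}
\item[(a)] For some $C=C(p_0)$, the guarantee of Theorem~\ref{thm:main} holds
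with $\lceil(\ell/d(\ell))^{C}\rceil$ traces, where
$\ell=\lceil C\ln(1/\epsilon)\rceil$.
\item[(b)] Let $\epsilon$ be smaller than an absolute constant,
$n\ge1/\epsilon$, and $\ell'=\lfloor\frac14\log_2(1/\epsilon)\rfloor$. Every
algorithm that uses at most $1/(4d(\ell'))$ traces has
$\Pr[\ED(s,\hat s)\le\epsilon n]\le1/2$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} follows at once from Theorems~\ref{thm:worst}
and~\ref{thm:equiv}(a).

\subsection{Related Work}

Davies et al.~\cite{DRRS} studied approximate reconstruction for special classes
of strings. For random strings and the deletion channel, Chen et
al.~\cite{CDLSS22} showed that the optimal error with $m=O(1/\delta)$ traces is
$n(\delta m)^{\Theta(m)}$, and asked what happens for larger $m$.
Theorems~\ref{thm:main} and~\ref{thm:equiv} address that question. They do not
replace the bound of~\cite{CDLSS22} in its own range.

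In the worst case, the bound $\exp(O(n^{1/3}))$ of~\cite{DOS,NP} was improved to
$\exp(\tilde O(n^{1/5}))$ by Chase~\cite{Cha}, and Rubinstein~\cite{Rub}
extended this to insertions. For the deletion channel, Burudgunte, Valiant and
Wang~\cite{BVW} recently proved the first quasipolynomial bound. Two later
preprints give, for every fixed deletion probability, an upper bound of
$\exp(O((\log n)^3(\log\log n)^6))$~\cite{OAIa} and a lower bound of
$n^{\Omega(\log\log n)}$~\cite{OAIb}. We quote only the stated bounds of these
two preprints, and none of our four theorems depends on them.

Rubinstein~\cite{Rub}, building on Holden et al.~\cite{HPPZ}, reduced exact
average-case reconstruction to a \emph{shifted} worst-case problem, which also
has false samples and an unknown infinite suffix. Theorem~\ref{thm:equiv}(a)
reduces to the ordinary worst-case problem, and this is why it has a converse.
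The converse uses the block-planting idea of~\cite{MPV,CDLSS22}.

\subsection{Technical Overview}

The proof of Theorem~\ref{thm:worst} follows the plan of~\cite{BVW}. Start with
the statistic that reads the first position where two strings $x,y$ differ. In
each round, multiply statistics together to get one that still sees the
difference when it is blurred over a roughly squared distance. As in~\cite{BVW},
the abrupt onset of the difference is what forces its Fourier transform to be
large. There are about $\log_2\log n$ rounds. If each round raises the signal to
the power $\lambda$, the final signal is about
$\exp(-(\log n)^{\log_2\lambda})$.

We bring $\lambda$ arbitrarily close to $4$. A windowed Fourier coefficient
oscillates as the window moves, so blurring destroys it. A product of
coefficients whose frequencies sum to almost zero survives. Suppose that all
such products with at most four factors agree on $x$ and $y$. For \emph{every}
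small $\nu$ we find two large coefficients whose frequencies differ by $\nu$,
and use their product as a phase reference at frequency $\nu$. Comparing two
neighboring references takes four factors. Walking from $\nu=0$, we find that
all references agree on $x$ and $y$. Then the low-frequency coefficients agree
too, which is a contradiction. This argument replaces the linearity test
of~\cite{BVW}.

To evaluate products, \cite{BVW} split one deletion trace into several
independent ones. We instead define all statistics on the source string, and
show only once, at the end, that they can be read from a trace. This step allows
insertions. It uses the generating functions of~\cite{DOS,NP} in their
multi-point form~\cite{Cha,CDLSS21,Rub}.

For the reduction, we align all traces to one of them at successively finer
scales, as in~\cite{CP,CDLSS22}, using block sums and stopping times as
in~\cite{HPPZ}. This leaves an unknown shift of size $K=O(\log(1/\epsilon))$.
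Anchors are a standard way to remove such a shift~\cite{HMPW,CP}, but we never
locate an anchor in any individual trace. We take two substrings of length
$O(\log K)$ that are unique in the window, and express their indicators through
trace statistics by analytic continuation, as was done for subword counts
in~\cite{CDLSS21}. In expectation, this isolates an ordinary trace of the string
\emph{between} the two anchors, to which the definition of $d$ applies.

\subsection{Preliminaries}

From now on the alphabet is $\{-1,1\}$. We write $x[a,b]$ and $x(a,b]$ for the
substrings indexed by these intervals, and $\ED$ counts insertions and
deletions. The letters $c,C$ denote positive constants that may change between
occurrences and depend only on $p_0$, unless stated otherwise. For running
times, $\delta$ and $\iota$ are fixed rationals. The open unit disc is $\D$, and
$\ii=\sqrt{-1}$. For $F:\Z\to\mathbb C$ let $\Delta F(t)=F(t+1)-F(t)$, so that
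\begin{equation}\label{eq:leibniz}
 \Delta^j(FG)(t)=\sum_{l=0}^j\binom jl\Delta^lF(t)\,\Delta^{j-l}G(t+l).
\end{equation}
We use only textbook tools: the maximum principle, the three-lines theorem,
Cauchy's estimates, linear programming, and standard concentration inequalities.

\section{Probabilistic Generative Model}

\paragraph{Words.}
A trace of $x$ is a concatenation $Y_1Y_2\cdots$ of independent \emph{words}.
The word $Y_i$ consists of $G$ uniform symbols, where
$\Pr[G=g]=(1-\iota)\iota^g$. Independently, with probability
$\kappa=(1-p)/(1-\iota)$, the symbol $x_i$ is \emph{kept} and follows them. The
mean length of a word is $\mu=(1-\delta)/(1-\iota)$, and
$c\le\kappa\le\mu\le C$. The \emph{image} $Y_I$ of an interval $I$ is the
concatenation of its words.

\paragraph{Basic Properties.}
Adding a common prefix or suffix to two strings does not increase the distance
between their trace laws, since the extra words can be simulated. The channel is
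memoryless: if it is halted at a stopping time with current index $i$, its
remaining output is a fresh trace of $x_ix_{i+1}\cdots$. Word lengths have
geometric tails, so the lengths $|Y_I|$ obey Chernoff bounds.

\paragraph{Generating Functions.}
For $w\in\D$ put
\[
 \phi(w):=\E\,w^{|Y_i|}=\frac{\delta+(1-p)w}{1-\iota w},\qquad
 \psi(w):=\kappa\,\E\,w^{G}=\frac{1-p}{1-\iota w},
\]
and note that $|\psi(w)|\ge c$. For $i<i'$, let $g$ count the output symbols
after $Y_i$ and before the copy of $x_{i'}$. Then
\begin{equation}\label{eq:gap}
 \E\big[w^g\,\mathbf 1\{x_{i'}\text{ is kept}\}\big]=\psi(w)\phi(w)^{i'-i-1},
\end{equation}
and this random variable depends only on how the words $i+1,\dots,i'$ are
generated. Traces thus give access to power series at points of $\phi(\D)$. The
next lemma reaches other points.

For $H\ge1$, call $z\in\D$ \emph{$H$-tame} if $|1-z|^2\le H(1-|z|^2)$. For
$z\in\D^q$ let $\Pi(z)=\prod_j(1-|z_j|)$, and apply $\phi$ coordinatewise.

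\begin{lemma}\label{lem:extrap}
Let $\Phi$ be a power series in $q\ge1$ variables with coefficients of modulus
at most $1$, and let $z_1,\dots,z_q$ be $H$-tame. There is $w\in\D^q$ such that
$1-|w_j|\ge c(1-|z_j|)$ for all $j$, and
\[
 \Pi(z)\,|\Phi(\phi(w))|\ge\big(c^q\,\Pi(z)\,|\Phi(z)|\big)^{CH}.
\]
\end{lemma}

\begin{proof}
The map $\omega(z)=(1+z)/(1-z)$ sends $\D$ onto the right half-plane. With
$a=p/(1-\delta)\le C$, direct computation gives
\[
 \re\omega(z)=\frac{1-|z|^2}{|1-z|^2},\qquad
 1-|z|^2=\frac{4\re\omega(z)}{|\omega(z)+1|^2},\qquad
 \omega(\phi(w))=\frac{\omega(w)}{\mu}+a.
\]
Let $\tau$ range over the rectangle $-\frac1{2H}\le\re\tau\le a+1$,
$|\im\tau|\le1$, and put $z_j(\tau)=\omega^{-1}(\omega(z_j)+\tau)$. The first
identity gives $\re\omega(z_j)\ge1/H$, and then the second gives
$1-|z_j(\tau)|\ge c(1-|z_j|)$. Hence $F(\tau)=c^q\Pi(z)\Phi(z(\tau))$ is
analytic and $|F|\le1$.

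On the right side of the rectangle, $z_j(\tau)=\phi(w_j)$, where
$\omega(w_j)=\mu(\omega(z_j)+\tau-a)$. The second identity again gives
$1-|w_j|\ge c(1-|z_j|)$. Let $M$ be the maximum of $|F|$ on this side. The
harmonic function
\[
 U(\tau)=\frac{\sinh\big(\frac\pi2(\re\tau+\frac1{2H})\big)
 \cos\big(\frac\pi2\im\tau\big)}{\sinh\big(\frac\pi2(a+2)\big)}
\]
lies in $[0,1]$ on this side and vanishes on the other three. By the maximum
principle, $|F(0)|\le M^{U(0)}$. Since $U(0)\ge c/H$, we get
$M\ge|F(0)|^{CH}$.
\end{proof}

\section{Separation under the Insertion-Deletion Channel}

In this section we prove Theorem~\ref{thm:worst}. We define a class of
statistics and show that they can be read from traces (Lemma~\ref{lem:read}). We
then show how to pass from one scale to a larger one (Lemma~\ref{lem:step}), and
iterate. Throughout, $x,y\in\{-1,1\}^{\Z}$ agree at all negative positions and
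differ at position $0$.

\paragraph{Tree Statistics.}
Take a finite rooted tree in which each edge $e$ has a \emph{rate} $\sigma_e>0$
and a \emph{frequency} $\theta_e\in\mathbb R$. Give the edges independent
geometric lengths, $\Pr[L_e=l]=(1-e^{-\sigma_e})e^{-\sigma_el}$ for $l\ge0$.
Place the root at $t$, and place each child $L_e$ positions to the right of its
parent. The associated \emph{statistic} $f$ is
\[
 f_x(t):=\E\Big[\prod_e e^{-\ii\theta_eL_e}
 \prod_{\text{leaves }v}x_{\mathrm{position}(v)}\Big].
\]
Always $|f_x(t)|\le1$. The one-vertex tree gives the \emph{trivial} statistic
$f_x(t)=x_t$. Negating all frequencies conjugates a statistic, and identifying
the roots of nontrivial trees multiplies their statistics.

\begin{lemma}\label{lem:read}
Let $A\ge1$. Suppose that $f$ has at most $k$ edges, each satisfying
$|\theta_e|\le A\sigma_e$ or $k\theta_e^2\le\sigma_e$. Then for every $t$,
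\[
 \TV\big(R(x[t,\infty)),R(y[t,\infty))\big)
 \ge\big(c^{k+1}|f_x(t)-f_y(t)|\big)^{CA}.
\]
\end{lemma}

\begin{proof}
Reindex so that $t=1$, and assume that $\alpha:=|f_x(1)-f_y(1)|>0$. For
$z\in\D^q$ and $b\in\{0,1\}^q$, define the \emph{chain}
\[
 \Pi(z)\sum_{0=i_0<i_1<\dots<i_q}\ \prod_{j=1}^q
 x_{i_j}^{b_j}\,z_j^{\,i_j-i_{j-1}-1}.
\]
Its \emph{signal} is the modulus of the difference of its values on $x$ and $y$.

We first pass from the tree to a chain. Let $1=i_1<\dots<i_q$ be the positions
occupied by vertices, so $q\le k+1$. Condition on $q$ and on the set of vertices
at the $j$-th position, for every $j$. For $j\ge2$, let $\sigma^{(j)}>0$ and
$\theta^{(j)}$ be the total rate and total frequency of the edges that span
$[i_{j-1},i_j]$. The gaps $i_j-i_{j-1}-1$ are now independent and geometric,
with rates $\sigma^{(j)}$. So the conditional expectation is a unimodular
constant times a chain, where $z_1=0$, $z_j=e^{-\sigma^{(j)}-\ii\theta^{(j)}}$,
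and $b_j$ is the parity of the number of leaves at $i_j$. By averaging, one of
these chains has signal at least $\alpha$.

Its parameters are $4A$-tame. Indeed, dropping the superscript, we can write
$\theta=\theta'+\theta''$ with $|\theta'|\le A\sigma$ and, by Cauchy--Schwarz,
$(\theta'')^2\le\sigma$. Therefore
\[
 \frac{|1-z_j|^2}{1-|z_j|^2}
 =\tanh\frac\sigma2+\frac{2\sin^2(\theta/2)}{\sinh\sigma}
 \le1+\frac{2|\theta'|+(\theta'')^2}{\sigma}\le4A.
\]

Next we remove the indices with $b_j=0$, from right to left. If $j$ is the last
index, summing over $i_j$ gives the factor $(1-|z_j|)/(1-z_j)$, and dropping it
does not decrease the signal. Otherwise let $\varrho=1-|z_j|$. One of the
circles of radius $\varrho/4$ and $\varrho/2$ around $z_j$ is at distance at
least $\varrho/8$ from $z_{j+1}$. By the maximum principle, applied without the
factor $\Pi(z)$, we can move $z_j$ to a point $z_j'$ of this circle and lose at
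most a factor $2$ in the signal. The new point is $36A$-tame, and
\[
 1-|z_j'|\le12|z_j'-z_{j+1}|,\qquad 1-|z_{j+1}|\le13|z_j'-z_{j+1}|.
\]
Summing over $i_j$ produces $((z_j')^g-z_{j+1}^g)/(z_j'-z_{j+1})$, where
$g=i_{j+1}-i_{j-1}-1$. The chain is thus a combination of two shorter chains,
with coefficients of modulus at most $12$ and $13$. We keep the one with the
larger signal. No parameter is moved twice. We end with a nonempty chain that
has all $b_j=1$, $36A$-tame parameters, and signal at least $50^{-k-1}\alpha$.

This signal equals $2\Pi(z)|\Phi(z)|$, where the coefficients of $\Phi$ are
$\frac12(\prod_jx_{i_j}-\prod_jy_{i_j})$. Take $w$ from Lemma~\ref{lem:extrap},
and let $Z$ be the chain with parameters $w$ and all $b_j=1$, evaluated on the
\emph{trace}. Then $|Z|\le1$. Terms that contain an inserted symbol have mean
zero. By~\eqref{eq:gap}, the expectations of $Z$ under $x$ and $y$ therefore
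differ by $2\Pi(w)\Phi(\phi(w))\prod_j\psi(w_j)$. The modulus of this difference
is at most twice the total variation distance, and the lemma follows.
\end{proof}

\paragraph{Pairs of Large Fourier Coefficients.}
For a summable $E:\Z\to\mathbb C$ whose support is bounded below, write
$\hat E(\zeta)=\sum_tE(t)e^{-\zeta t}$ for $\re\zeta\ge0$.

\begin{lemma}\label{lem:pair}
Suppose that $|E(t_0)|\ge\beta>0$ for some $t_0\le0$, and that
$\sum_t|E(t)|e^{-\sigma t}\le\beta e^{\Lambda}$ for all $\sigma\in[0,\sigma_0]$,
where $\sigma_0>0$ and $\Lambda\ge2$. Then for every real $\nu$ with
$|\nu|\le\sigma_0/(6\Lambda^2)$ there is a real $\theta$ with
\[
 |\hat E(\ii\theta)\,\hat E(\ii\theta+\ii\nu)|\ge e^{-6}\beta^2.
\]
If $E$ vanishes on the negative integers, this holds for every real $\nu$.
\end{lemma}

\begin{proof}
Let $F(\zeta)=\hat E(\zeta)\hat E(\zeta+\ii\nu)$ and
$X=\max_\theta|F(\ii\theta)|$. If $E$ vanishes on the negative integers, then
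$t_0=0$, and $F$ is a power series in $e^{-\zeta}$ with constant term $E(0)^2$.
Thus $X\ge\beta^2$.

In general, $M(\sigma)=\max_\theta|\hat E(\sigma+\ii\theta)|$ lies in
$[\beta,\beta e^\Lambda]$ for $\sigma\in[0,\sigma_0]$, and $\ln M$ is convex by
the three-lines theorem. Put $\sigma_1=\sigma_0/\Lambda$. Convexity on
$[0,\sigma_1]$ and on $[\sigma_1,2\sigma_1]$ gives $M(\sigma)\le eM(\sigma_1)$
whenever $|\sigma-\sigma_1|\le\sigma_1/\Lambda$. By Cauchy's estimate,
$|\hat E'|\le eM(\sigma_1)\Lambda^2/\sigma_0$ on the line $\re\zeta=\sigma_1$.
At a point of this line where $|\hat E|$ is largest, we get
$|F|\ge M(\sigma_1)^2/2\ge\beta^2/2$. The three-lines theorem for $F$ now gives
$\beta^2/2\le X^{1-1/\Lambda}(\beta^2e^{2\Lambda})^{1/\Lambda}$. Hence
$X\ge\beta^2/(4e^4)$.
\end{proof}

\paragraph{Increasing the Scale.}
For positive integers $W,B$, a statistic $f$ is a \emph{$(W,B)$-witness} if
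\begin{enumerate}
\item[(a)] it has at most $10B\ln B$ edges, all of rate at least $1/W$;
\item[(b)] $\|\Delta^jf_x\|_\infty,\|\Delta^jf_y\|_\infty\le(9/W)^j$ for all
$j\le3B$; and
\item[(c)] $|f_x(t_0)-f_y(t_0)|\ge e^{-B}$ for some $t_0\in[-7BW,1-W]$.
\end{enumerate}
The trivial statistic is a $(1,B)$-witness for every $B$, with $t_0=0$.

\begin{lemma}\label{lem:step}
There is an absolute constant $C_0$ such that the following holds. Let $r,W',B$
be positive integers with $B\ge C_0r\ln(2BW')$, and let $f^i$ be a
$(W_i,B)$-witness for $i=0,\dots,r$. Assume that either
\begin{itemize}
\item $W_{i+1}\ge B^3W_i$ for all $i<r$, and $W'\ge7BW_r$; or
\item every $f^i$ is trivial and every $W_i$ equals $1$.
\end{itemize}
Then there is a $(W',B')$-witness with $B'=\lceil(4+3/r)B\rceil$. Each of its
edges either is a copy of an edge of some $f^i$, or has rate $1/W'$ and
frequency at most $50/W_0$ in absolute value.
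\end{lemma}

\begin{proof}
\emph{The window.} Let $h$ be the mass function of a sum of $3B'$ independent
geometric variables of rate $1/W'$. Taking one difference of each of $j$
convolution factors gives
\begin{equation}\label{eq:smooth}
 \|\Delta^jh\|_1\le(2/W')^j\qquad(j\le3B').
\end{equation}
The mean of $h$ is at most $3B'W'$. By Markov's inequality, some
$u^*\in[0,6B'W']$ has $h(u^*)\ge1/(14B'W')$. The negative binomial formula gives
$h(u+1)\ge e^{-1/W'}h(u)$, so $h\ge1/(40B'W')$ on $[u^*,u^*+W']$. Set
\[
 t'=-u^*-W',\qquad \beta=\frac{e^{-B}}{40B'W'},\qquad
 \gamma=\frac{e^{-6}\beta^2}{2},\qquad \alpha=e^{-B'}.
\]
If $C_0$ is large, then $B$ is large, $\gamma\ge e^{-(2+1/(8r))B}$, and
$200W'\le e^{B/(4r)}$. Consequently
\begin{equation}\label{eq:params}
 \gamma>3e^{-5B/2},\qquad 200W'\alpha/\gamma^2\le e^{-5B/(2r)}.
\end{equation}

\emph{Probes.} For $\theta\in[-\pi,\pi]$, attach above the root of $f^i$ a path
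of $3B'$ edges of rate $1/W'$ and frequency $\theta$. The result is the
\emph{probe} of $f^i$ at frequency $\theta$,
\[
 P_x(t)=\sum_uh(u)e^{-\ii\theta u}f^i_x(t+u).
\]
When the argument of a statistic is omitted, it is $t'$. Let $D_i=f^i_x-f^i_y$
and $E_i(t)=h(t-t')D_i(t)$, so that $|P_x-P_y|=|\hat E_i(\ii\theta)|$. Call $P$
\emph{strong} if $|P_x-P_y|\ge\gamma$. The point $t_0$ of $f^i$ lies in
$[-W',0]$, so $|E_i(t_0)|\ge\beta$. By Fourier inversion, every $f^i$ has a
strong probe.

By~\eqref{eq:leibniz}, \eqref{eq:smooth} and (b), we have
$\|\Delta^{3B}E_i\|_1\le2(11/W_i)^{3B}$. For $50/W_i\le|\theta|\le\pi$, this
gives $|\hat E_i(\ii\theta)|\le2(11\pi/100)^{3B}\le2e^{-3B}<\gamma$. So strong
probes of $f^i$ have $|\theta|\le50/W_i$.

For $t<0$, the expressions defining $f^i_x(t)$ and $f^i_y(t)$ differ only when
$\sum_eL_e\ge|t|$. For $0\le\sigma\le1/(2W_i)$ we have $\E e^{\sigma L_e}\le2$,
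and hence $|D_i(t)|e^{-\sigma t}\le2^{1+10B\ln B}$ for all $t$. Thus
Lemma~\ref{lem:pair} applies to $E_i$ with $\sigma_0=1/(2W_i)$ and
$\Lambda=10B\ln B$. Under the first assumption of the present lemma,
$50/W_{i+1}\le\sigma_0/(6\Lambda^2)$. Under the second, $E_i$ vanishes on the
negative integers. In both cases, for every $i<r$ and $|\nu|\le50/W_{i+1}$ there
are probes $P,P'$ of $f^i$, with frequencies $\theta$ and $\theta+\nu$ modulo
$2\pi$, such that
\begin{equation}\label{eq:ref}
 |P_x-P_y|\cdot|P'_x-P'_y|\ge2\gamma.
\end{equation}
Each factor is at most $2$, so both probes are strong.

\emph{Candidates.} Assign frequency $-\theta$ to the conjugate of a probe of
frequency $\theta$. A \emph{candidate} is a product of one to four strong probes
or their conjugates, whose total frequency $\Theta$ is within $1/W'$ of
$2\pi\Z$. Its edges are of the kind stated in the lemma. There are at most
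$40B\ln B+12B'\le10B'\ln B'$ of them, so it satisfies (a) for $(W',B')$.

By~\eqref{eq:smooth}, the $j$-th difference of $e^{-\ii\theta t}P_x(t)$ is at
most $(2/W')^j$ in modulus for $j\le3B'$, and likewise for $y$. The $j$-th
difference of $e^{\ii\Theta t}$ is at most $(1/W')^j$. By~\eqref{eq:leibniz},
every candidate satisfies (b) for $(W',B')$. Since $t'\in[-7B'W',-W']$, we are
done unless
\begin{equation}\label{eq:contra}
 |F_x-F_y|<\alpha\quad\text{for every candidate }F.
\end{equation}

\emph{Comparing phases.} Assume~\eqref{eq:contra}, and let $P$ be strong. One of
$|P_x|,|P_y|$ is at least $\gamma/2$. Their squares differ by less than
$\alpha\le\gamma^2/8$, because $P\bar P$ is a candidate. Hence
$|P_y/P_x|^2\in[\frac12,2]$. It follows that $\rho(P):=|P_y/P_x-1|$ lies in
$[\gamma,3]$, and that $|P_x|=|P_x-P_y|/\rho(P)\ge\gamma/3$. Let $\rho_i$ be the
supremum of $\rho(P)$ over the strong probes of $f^i$. We claim that
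\begin{equation}\label{eq:contract}
 \rho_{i+1}\le\frac{200W'\alpha}{\gamma^2}\,\rho_i\qquad(i<r).
\end{equation}
By~\eqref{eq:params}, this gives $\rho_r\le3e^{-5B/2}<\gamma$, the desired
contradiction.

For each $|\nu|\le50/W_{i+1}$, fix probes as in~\eqref{eq:ref}, and let
$T^\nu=P'\bar P$ and $v_\nu=T^\nu_y/T^\nu_x$. Then $|v_\nu|\ge\frac12$ and
$1\ge|T^\nu_x|\ge\lambda$, where $\lambda:=2\gamma/\rho_i^2$. Put
$\xi=\alpha/\lambda^2\le7\alpha\rho_i/\gamma^2$. If $|\nu-\nu'|\le1/W'$, then
$T^\nu\overline{T^{\nu'}}$ and $T^{\nu'}\overline{T^{\nu'}}$ are candidates, so
\[
 |v_\nu\bar v_{\nu'}-1|\le\xi,\qquad |v_{\nu'}\bar v_{\nu'}-1|\le\xi,
 \qquad\text{and therefore}\qquad|v_\nu-v_{\nu'}|\le4\xi.
\]
Also $|v_0-1|\le\alpha/\lambda\le\xi$, since $T^0$ is a candidate.

Now let $S$ be a strong probe of $f^{i+1}$. Its frequency $\nu$ satisfies
$|\nu|\le\min\{\pi,50/W_{i+1}\}$. Going from $0$ to $\nu$ in $4W'$ equal steps
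gives $|v_\nu-1|\le17W'\xi$. The candidate $S\overline{T^\nu}$ gives
\[
 \Big|\frac{S_y}{S_x}\bar v_\nu-1\Big|\le\frac{3\alpha}{\gamma\lambda}
 \le\frac{5\alpha\rho_i}{\gamma^2}.
\]
So $\rho(S)\le5\alpha\rho_i/\gamma^2+17\sqrt2\,W'\xi
\le200W'\alpha\rho_i/\gamma^2$, which proves~\eqref{eq:contract}.
\end{proof}

We iterate the lemma in two phases, one for each edge condition in
Lemma~\ref{lem:read}.

\begin{proof}[Proof of Theorem~\ref{thm:worst}]
Fix an integer $r\ge3$ with $\log_2(4+3/r)+1/r<2+\eta$. In this proof, constants
may depend on $r$. Since $d$ is nonincreasing, we may assume that $n$ is large.

Let $v\ne v'$ with $|v|\le|v'|\le n$. Extend both strings by a common infinite
prefix and a common infinite suffix. If $v$ is a prefix of $v'$, let the suffix
begin with the symbol opposite to $v'_{|v|+1}$. Index the resulting strings
$x,y$ so that they first differ at $0$. Then $v$ and $v'$ begin at a position
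that is at least $1-n$. Put
\[
 \ell=\ln n,\quad A=\ell^{1/r},\quad Q=\lceil\ell\rceil^9,\quad
 J_1=20r(3r+2),\quad J_2=\lceil\log_2\ell\rceil.
\]
Let $B_0=\lceil(\ln\ell)^2\rceil$ and $B_{j+1}=\lceil(4+3/r)B_j\rceil$. Then
$4^jB_0\le B_j\le2(4+3/r)^jB_0$, and $B_j\le\ell^{2.4}$ for $j\le J_1+J_2$. Call
a witness \emph{admissible} if each edge satisfies $|\theta_e|\le A\sigma_e$ or
$\ell^3\theta_e^2\le\sigma_e$. Whenever we apply Lemma~\ref{lem:step} below with
$B=B_j$, we have $\ln(2B_jW')=O(2^j\ln\ell)$, so its hypothesis on $B$ holds.

\emph{First phase.} We claim that for $j\le J_1$ there is an admissible
$(W,B_j)$-witness for every positive integer $W\le A^{j/2}$. For $j=0$, take the
trivial statistic. Now let $W'\le A^{(j+1)/2}$. If $W'\le A/50$, apply
Lemma~\ref{lem:step} to trivial statistics. Otherwise let
$W_i=\lceil50W'/A\rceil B_j^{3i}$. Since $B_j=O((\ln\ell)^2)$ in this phase,
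$7B_jW_r\le W'/\sqrt A\le A^{j/2}$. So the required witnesses exist and the
lemma applies. In both cases the new edges have
$|\theta_e|\le50/W_0\le A/W'=A\sigma_e$.

\emph{Second phase.} Let $V_j=Q^{(r+1)(2^j+1)}$. We claim that for $j\le J_2$
there are admissible $(V_jQ^i,B_{J_1+j})$-witnesses for $i=0,\dots,r$. For $j=0$
this follows from the first phase, as $V_0Q^r=Q^{3r+2}\le A^{J_1/2}$. For the
inductive step, apply Lemma~\ref{lem:step} with $W_i=V_jQ^i$ to each target
$W'\in\{V_{j+1},V_{j+1}Q,\dots,V_{j+1}Q^r\}$. We have $Q\ge B_{J_1+j}^3$ and
$V_jQ^{r+1}\le W'\le V_j^2/Q$. So the lemma applies, and the new edges satisfy
$\theta_e^2/\sigma_e\le2500/Q\le\ell^{-3}$.

Since $V_{J_2}\ge n$, we obtain an admissible witness with $t_0\le1-n$ and
$B\le\ell^{\log_2(4+3/r)+o(1)}$. It has $k\le10B\ln B\le\ell^3$ edges. The
strings $x[t_0,\infty)$ and $y[t_0,\infty)$ are $v$ and $v'$ with common
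padding. By Lemma~\ref{lem:read},
\[
 \TV(R(v),R(v'))\ge\exp(-CAB\ln B)\ge\exp(-C\ell^{2+\eta}).\qedhere
\]
\end{proof}

\section{Robustness to Unknown Shifts}

In this section we recover most of a short string from traces that start at
unknown positions. Let $K$ be a sufficiently large even integer, and let
$k=\lceil4\log_2(40K)\rceil$. A \emph{window} is a string $x$ of length $40K$,
and its \emph{core} is $x(4K,36K]$. A position is \emph{repeated} if the
length-$k$ substring that starts there also starts elsewhere in $x$. The window
is \emph{typical} if at most $K/100$ positions are repeated. In a typical
window, no substring of length at least $K/50$ occurs twice.

\begin{claim}\label{clm:typical}
A uniformly random window is typical with probability at least $1-2^{-K/400}$.
\end{claim}

\begin{proof}
In an atypical window, more than $K/200$ positions start a length-$k$ substring
that also starts earlier. We can choose $q=\lceil K/(200k)\rceil$ of these
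substrings to be disjoint. For fixed positions and fixed earlier occurrences,
revealing the symbols from left to right shows that this has probability
$2^{-kq}$. A union bound gives $(40K)^{2q}2^{-kq}\le2^{-kq/2}$.
\end{proof}

Let $N=\lfloor39\mu K\rfloor$. A \emph{sample} of $x$ with start $I\in[K]$
consists of the first $N$ symbols of a trace of $x[I,40K]$, or of the whole
trace if it is shorter. Let $\cP(x)$ be the convex hull of these $K$ laws.

\begin{lemma}\label{lem:shift}
Let $x,x'$ be typical windows, and suppose that the core of $x$ is not a
substring of $x'$. Then $\TV(P,P')\ge d_*:=(d(40K)/K)^C$ for all $P\in\cP(x)$
and $P'\in\cP(x')$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:worst}, errors of size $K^Ce^{-cK}$ are negligible compared
with any fixed power of $d(40K)/K$. We use this twice below.

\emph{Two anchors.} Among any $K-1$ consecutive starting positions in $x$, at
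least $0.98K$ are not repeated, and they carry distinct length-$k$ substrings.
At most $K/100$ length-$k$ strings occur twice in $x'$. So there are
$t_1\in(2K,3K]$ and $t_2\in(36K+1,37K]$ such that the length-$k$ strings
$a_1,a_2$ starting there occur exactly once in $x$ and at most once in $x'$.

Let $\tilde R(v)$ be the law of a trace of $v$ followed by the $G$ inserted
symbols of one more word. If $U$ is the operator on measures that appends a
uniform symbol, then $R(v)=(1-\iota)^{-1}(1-\iota U)\tilde R(v)$. Therefore
$\TV(\tilde R(v),\tilde R(v'))\ge c\TV(R(v),R(v'))$ for all $v,v'$.

Fix a random start $I$ that realizes $P$. Let $\wt(i)$ be the probability that
$I\le i$ and that $x_i$ is kept and lands among the first $3.25\mu K$ output
symbols. Let $g$ be a function on strings, with $|g|\le1$, that vanishes on
strings longer than $35.25\mu K$. Write $\bar g(v)$ for its mean under
$\tilde R(v)$. With
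$\chi_b(i)=x_i\cdot\mathbf 1\{x[i+1,i+k]=a_b\}\cdot x_{i+k+1}$, define
\[
 S=\sum_{i'\ge i+k+2}\wt(i)\,\chi_1(i)\,\chi_2(i')\,\bar g(x[i+k+2,i'-1]),
\]
where all indices stay inside the window. Define $S'$ in the same way from $x'$
and $P'$, with the same $a_1,a_2,g$.

By the choice of the anchors, $S=\alpha\,\bar g(v)$, where
$|\alpha|\in[\kappa/2,1]$ and $v=x[t_1+k+1,t_2-2]$. This string contains the
core, and $|v|\le35K$. Similarly $S'=\alpha'\bar g(v')$ for a substring $v'$ of
$x'$ and some $|\alpha'|\le1$, possibly zero. In particular $v'\ne v$. None of
$\alpha,\alpha',v,v'$ depends on $g$.

We can choose $g$ so that $|S-S'|\ge c\,d(40K)$. If $|v'|>35.1K$, take the
indicator of having length at most $35.05\mu K$. Otherwise, both $\tilde R(v)$
and $\tilde R(v')$ put mass at most $e^{-cK}$ on strings longer than
$35.25\mu K$. On the remaining strings, let $g$ be the sign of
$\alpha\tilde R(v)-\alpha'\tilde R(v')$. This works because
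\[
 \|\alpha\tilde R(v)-\alpha'\tilde R(v')\|_1
 \ge\max\big\{|\alpha-\alpha'|,\
 |\alpha|\,\|\tilde R(v)-\tilde R(v')\|_1-|\alpha-\alpha'|\big\}
 \ge|\alpha|\TV(\tilde R(v),\tilde R(v')).
\]

\emph{Reading $S$ from a sample.} For $h_1,h_2\in[2,k+2]$, consider tuples
$i_1<\dots<i_{h_1}<i'_1<\dots<i'_{h_2}$ of positions in the window. Let
$g_1,\dots,g_q$ be the $q=h_1+h_2-2$ gaps $i_{l+1}-i_l-1$ and $i'_{l+1}-i'_l-1$
inside the two groups. Define
\[
 \Phi(z)=\sum_{\text{tuples}}\wt(i_1)\prod_lx_{i_l}\prod_lx_{i'_l}\cdot
 \bar g(x[i_{h_1}+1,i'_1-1])\prod_{l=1}^qz_l^{g_l},
\]
and define $\Phi'$ likewise. Their coefficients have modulus at most $(40K)^2$.

Expanding the indicator writes $\chi_b(i)$ as an average of signed monomials,
each of which contains $x_i$ and $x_{i+k+1}$. So $S-S'$ is an average of signed
coefficients of the polynomials $\Phi-\Phi'$, taken at monomials of degree at
most $2k$. By Cauchy's estimate, there are $h_1,h_2$ and a point with all
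$|z_l|=\frac12$ at which $|\Phi-\Phi'|\ge4^{-k}|S-S'|$. These $z_l$ are
$3$-tame, and $k,q=O(\log K)$. Lemma~\ref{lem:extrap}, applied to
$(\Phi-\Phi')/(2(40K)^2)$, gives $w$ with all $|w_l|\le1-c$ and
\begin{equation}\label{eq:anchor}
 |(\Phi-\Phi')(\phi(w))|\ge(d(40K)/K)^C.
\end{equation}

Let $Z$ be the analogous sum over tuples of positions in the full trace of
$x[I,40K]$, with $\mathbf 1\{i_1\le3.25\mu K\}$, $g$ and $w$ in place of
$\wt(i_1)$, $\bar g$ and $z$. A tuple that contains an inserted symbol
contributes zero in expectation, as that symbol is independent of all the other
factors. By~\eqref{eq:gap},
\[
 \E Z=\kappa\,\Phi(\phi(w))\prod_l\psi(w_l),
\]
where $\kappa$ accounts for keeping $x_{i'_1}$. The same holds for $x'$.

Let $Z_0$ be the part of $Z$ that uses only the first $N$ symbols. It is a
function of the sample, and $|Z_0|\le CK^2\prod_l(1-|w_l|)^{-1}\le K^C$. Every
nonzero term omitted from $Z_0$ has $\sum_lg_l\ge\mu K/3$, so
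$|Z-Z_0|\le K^Ce^{-cK}$. Comparing the expectations of $Z_0$ under $P$ and $P'$,
and using~\eqref{eq:anchor}, proves the lemma.
\end{proof}

\begin{lemma}\label{lem:decoder}
Let $m\ge60K/d_*^2$. There is a deterministic \emph{decoder}, running in time
$m2^{O(K)}$, that maps $m$ samples to a string of length $32K$. If they are
independent samples of a typical window $x$, with arbitrary fixed starts in
$[K]$, then the output is a substring of $x$ with probability at least
$1-e^{-K}$.
\end{lemma}

\begin{proof}
Consider each ordered pair $(x',x'')$ of typical windows in which the core of
$x'$ is not a substring of $x''$. By Lemma~\ref{lem:shift} and the minimax
theorem, there are a $[0,1]$-valued function on samples and a threshold $b$ such
that the mean of the function is at most $b-d_*/2$ on $\cP(x')$ and at least
$b+d_*/2$ on $\cP(x'')$. They are found by maximizing the margin in a linear
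program of size $2^{O(K)}$. Eliminate $x'$ if the empirical mean exceeds $b$.
Output the core of the first typical window that survives, or an arbitrary
string of length $32K$ if none does.

By Hoeffding's inequality, all tests that involve $x$ give the right answer,
except with probability $2^{40K+1}e^{-md_*^2/2}\le e^{-K}$. In that case $x$
survives, and the core of every survivor is a substring of $x$.
\end{proof}

\section{Near-Linear-Time Approximate Trace Reconstruction}

In this section we prove Theorems~\ref{thm:equiv} and~\ref{thm:three}. Let
$s_0,\dots,s_m$ be traces of a uniformly random $s$, and let $Y^j_u$ be the
words of $s_j$. Let $e_j(u)=|Y^j_1\cdots Y^j_u|$, and let $u(a)$ be the index of
the word that contains position $a$ of $s_0$. We need the following test, whose
analysis is in Appendix~\ref{app:test}.

\begin{lemma}\label{lem:test}
For every integer $L\ge C$ there is a test on pairs of strings of length $L$,
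computable in time $O(L^2)$, with the following property. Say that position
$\tau$ of $s_j$ \emph{$L$-matches} $a$ if $s_0(a-L,a]$ and $s_j(\tau-L,\tau]$
exist and pass the test. For each $u\in[n]$, the following event $\cA(u,L)$ has
probability at least $1-(m+1)e^{-cL}$.
\begin{enumerate}
\item[(i)] For all $j\ge0$ and all intervals
$I\subseteq[n]\cap[u-1000L/\mu,u+1000L/\mu]$, we have
$\big||Y^j_I|-\mu|I|\big|\le L/10$.
\item[(ii)] If $\mu u\ge5L$, then for all $j\ge1$ and all $a$ with $u(a)=u$, the
position $e_j(u)$ $L$-matches $a$, and no $\tau$ with
$2L\le|\tau-e_j(u)|\le10L$ does.
\end{enumerate}
\end{lemma}

\paragraph{Description of the algorithm.}
The parameter $K=O(\log n)$ is chosen below. We use any $m$ with
$60K/d_*^2\le m\le e^{\sqrt K}$ and discard extra traces. This range is nonempty
for large $K$, by Theorem~\ref{thm:worst}. Let $L_i=2^i\lfloor\mu K/10\rfloor$,
and let $h$ be the least index with $L_h\ge C\ln n$, for a large $C$. Call the
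positions $a\in[10L_h,|s_0|-500L_h]$ \emph{inner}.
\begin{enumerate}
\item \emph{Align.} For each $j\in[m]$, go through the inner positions $a$ in
order. Set $\tau_j^{h+1}(a)=\tau_j^h(a-1)$, or $\tau_j^{h+1}(a)=a$ for the first
one. For $i=h,\dots,0$, let $\tau^i_j(a)$ be the first position within distance
$6L_i$ of $\tau_j^{i+1}(a)$ that $L_i$-matches $a$. If there is none, let it be
$\tau_j^{i+1}(a)$. Write $\tau_j(a)=\tau_j^0(a)$.
\item \emph{Decode.} Let $a_0,\dots,a_T$ be the inner positions of the form
$a_l=10L_h+l\lfloor10\mu K\rfloor$. For each $l$, run the decoder on the strings
$s_j(\tau_j(a_l),\tau_j(a_l)+N]$, $j\in[m]$, and call its output $v_l$.
\item \emph{Join.} For $l<T$, let $z_l$ be the part of $v_l$ before the first
occurrence of the length-$K$ prefix of $v_{l+1}$. Let it be empty if there is no
occurrence. Output $\hat s=z_0z_1\cdots z_{T-1}$.
\end{enumerate}

\paragraph{Correctness proof.}
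Let $\cG=\bigcap_u\cA(u,L_h)$, so that $\Pr[\cG]\ge1-n^{-2}$. On $\cG$,
property (i) shows that every inner $a$ has $\mu u(a)\ge9L_h$ and
$u(a)\in[K/2,n-40K]$. For $u$ in this last range, put $o=u-K/2$ and call
$s(o,o+40K]$ the \emph{window of $u$}. Call $u$ \emph{aligned} if its window is
typical and $\cA(u,L_i)$ holds for all $i\le h$. By Claim~\ref{clm:typical} and
Lemma~\ref{lem:test}, $u$ is aligned with probability at least $1-e^{-cK}$.

\begin{claim}\label{clm:pointer}
Assume $\cG$, and let $a$ be inner with $u=u(a)$ aligned. Then
$\tau_j(a)\in(e_j(u)-2L_0,e_j(u)]$, and $\tau_j(a)$ is the first position after
$e_j(o)$ that $L_0$-matches $a$.
\end{claim}

\begin{proof}
Suppose that $\cA(u,L_i)$ holds and $|\tau_j^{i+1}(a)-e_j(u)|\le4L_i$. The
search range at level $i$ then contains all positions within $2L_i$ of $e_j(u)$,
and none farther than $10L_i$. By (ii), $\tau_j^i(a)$ is the first match in
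$(e_j(u)-2L_i,e_j(u)]$.

On $\cG$, property (i) gives $|e_j(u(a))-a|\le L_h$ for the first inner
position, and $|e_j(u(a))-e_j(u(a-1))|\le L_h$ for the others. By induction on
$a$, the supposition holds at level $h$ for every inner $a$. If $u$ is aligned,
it then holds at every level, by downward induction on $i$. Finally, (i) gives
$e_j(u)-e_j(o)\in[2L_0,10L_0]$, so by (ii) there is no earlier match after
$e_j(o)$.
\end{proof}

To apply Lemma~\ref{lem:decoder}, we replace the computed pointers by stopping
times. Fix $u$, and condition on $s$ and on the run of the channel that produces
$s_0$. For $a$ with $u(a)=u$, halt the $j$-th channel as soon as it outputs a
position after $e_j(o)$ that $L_0$-matches $a$, or when it completes $Y^j_u$,
whichever comes first. Its current index is then in $(o,o+K]$. The \emph{ideal
sample} consists of the next $N$ symbols that it produces from the window, or
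all of them if there are fewer.

Given the runs up to these times, the ideal samples are independent samples of
the window. Under the hypotheses of Claim~\ref{clm:pointer}, they are the
strings $s_j(\tau_j(a),\tau_j(a)+N]$, because by (i) the image of $(u,o+40K]$
has length at least $N$.

Call $u\in[K/2,n-40K]$ \emph{good} if it is aligned and, for every $a$ with
$u(a)=u$, the decoder maps the ideal samples to a substring of the window. Call
it \emph{bad} otherwise. The expected number of such $a$ is $\mu$, so $u$ is bad
with probability at most $e^{-cK}$. Let $X$ be the number of bad positions.

\begin{claim}\label{clm:join}
If $\cG$ holds and $\sum_u|Y^0_u|^2\le Cn$, then
$\ED(s,\hat s)\le C_1K\sqrt{nX}+O(\log n)$, where $C_1=C_1(p_0)$. If moreover
$X=0$, then $\hat s$ is $s$ with $O(\log n)$ symbols removed from each end.
\end{claim}

\begin{proof}
Let $u_l=u(a_l)$. If $u_l$ is good, then $v_l=s(b_l,b_l+32K]$ for some $b_l$
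with $0\le b_l-(u_l-K/2)\le8K$. In that case (i) also gives
$u_{l+1}-u_l\in[9K,11K]$ for $l<T$. So $b_l$ increases along the indices with
good $u_l$. If $u_l$ is bad, put $b_l=u_l$.

Call $l<T$ \emph{sound} if $u_l$ and $u_{l+1}$ are both good. Then
$b_{l+1}-b_l\in[K,19K]$, so the length-$K$ prefix of $v_{l+1}$ occurs in $v_l$.
By typicality it occurs only once, and $z_l=s(b_l,b_{l+1}]$. The sound pieces
therefore form a common subsequence of $s$ and $\hat s$.

By Cauchy--Schwarz, the number of unsound $l$ is at most
$2\sum_{u\text{ bad}}|Y_u^0|\le C\sqrt{nX}$. Each contributes at most $32K$
symbols to $\hat s$. The number of symbols of $s$ outside the sound pieces is
\[
 n-(b_T-b_0)+\sum_{l\text{ unsound}}(b_{l+1}-b_l)
 \le O(\log n)+\sum_{l\text{ unsound}}(u_{l+1}-u_l+16K),
\]
where $\cG$ controls the two ends. If $u_{l+1}-u_l>11K$, then every position
strictly between $u_l$ and $u_{l+1}$ violates (i) at scale $L_0$, and is bad.
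The last sum is thus at most $X+CK\sqrt{nX}$. Both statements follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}(a)]
By a fourth moment bound, $\sum_u|Y^0_u|^2\le Cn$ with probability
$1-O(n^{-2})$. Whether $u$ is aligned or good depends only on the source symbols
and channel choices at indices within $O(\log n)$ of $u$. Indeed, this is clear
for (i), and given (i), every substring in the other conditions comes from those
indices. By McDiarmid's inequality,
\begin{equation}\label{eq:conc}
 \Pr[X>\E X+\zeta n]\le\exp(-c\zeta^2n/\log^2n)\qquad(\zeta>0).
\end{equation}

If $\epsilon\ge n^{-1/5}$, choose $K=\Theta(\log(1/\epsilon))$ so large that
$e^{-cK}\le\zeta:=(\epsilon/(4C_1K))^2$. Then $X\le2\zeta n$ with probability at
least $1-n^{-2}$, and Claim~\ref{clm:join} gives $\ED(s,\hat s)\le\epsilon n$.

If $\epsilon<n^{-1/5}$, pad $s$ on each side with $n$ fresh random symbols, and
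extend the traces by simulating the channel on the pads. Run the algorithm on
the padded instance, with $K=\Theta(\log n)$ so large that $e^{-cK}\le n^{-3}$.
With probability $1-O(n^{-2})$, the output is the padded string without
$O(\log n)$ symbols at each end, and the second half of the left pad occurs in
it exactly once. The $n$ symbols after that occurrence are $s$.

In both cases $K=O(\log(1/\epsilon))$, and $(K/d(40K))^C$ traces suffice. Since
$d$ is nonincreasing, this gives the stated number of traces.
\end{proof}

\paragraph{Running time analysis.}
On $\cG$ all traces have length $O(n)$, and the algorithm may abort if they do
not. Step~1 spends $O(\log^3n)$ time per position and trace. Steps~2 and~3 spend
$m2^{O(K)}$ time per index $l$. Both $m$ and $2^{O(K)}$ are $\poly(1/\epsilon)$,
so the total is $\tilde O(n)\cdot\poly(1/\epsilon)$. This completes the proofs
of Theorem~\ref{thm:equiv}(a) and Theorem~\ref{thm:main}.

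\paragraph{For three traces.}
As in~\cite{CDK}, we cut the traces into corresponding pieces and take a
consensus of each triple. We save the logarithm because two nearby edits mislead
the consensus only when the source is constant between them.

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Let $m=2$, and choose $K=\Theta(\log(1/p))$ so that each position is aligned
with probability at least $1-p^4$. Let $M=\lceil p^{-1/2}\rceil$. For small
$c_0$, we have $M\ge1000K$ and $|\mu-1|\le0.01$. Run Step~1, whose analysis did
not use the lower bound on $m$, and put $\tau_0(a)=a$.

Every $M$-th inner position $a$ is a \emph{grid point}. At each grid point, look
for a string of length $K$ that occurs in all three segments
$s_j(\tau_j(a),\tau_j(a)+10K]$, and cut the three traces at the midpoints of
these occurrences. If there is none, cut at the positions $\tau_j(a)$.
Consecutive grid points define a \emph{block} of three pieces $y_0,y_1,y_2$,
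with $|y_0|\le2M$. (A piece is empty if its cuts are out of order.) For each
block, output a piece as follows.
\begin{itemize}
\item If $y_1=y_2$ and $\ED(y_0,y_1)\le2$, output $y_1$.
\item If the three pieces are distinct, and one is at edit distance $1$ from
both others, output that one.
\item Otherwise output $y_0$.
\end{itemize}
This takes time $O(|y_0|)$ per block, and $\tilde O(n)$ in total.

\emph{The cuts.} Call a grid point $a$ \emph{clean} if $u=u(a)$ is aligned and
the three channels make at most two edits in total on its window. Assume $\cG$,
and let $a$ be clean. By Claim~\ref{clm:pointer}, each segment lies in the image
of the window and contains the image of $(u,u+9K]$. So a common string exists.
Some trace has no edit on the window, and its occurrence is a copy of
$s(b-K/2,b+K/2]$ for some $b$.

In any other trace, the edits split the occurrence into at most three unedited
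stretches. By typicality, a stretch of length at least $K/50$ comes from the
same source positions as the corresponding part of the unedited occurrence. If
such a stretch contains or touches the cut, then the cut separates the copies of
$s[1,b]$ from those of $s(b,n]$. Otherwise there are two edits within $K/50+1$
of the cut, and both outer stretches are long. The occurrence then comes from
$s(b-K/2,b+K/2]$ and is equal to it. So the two edits cancel, and we regard
these symbols as copied without edits. Either way, all three cuts correspond to
the same cut $b$ of $s$.

\emph{The blocks.} The cuts of $s_0$ split $s$ into consecutive pieces, where we
split at $b$ for clean grid points. Each $y_0$ arises from its piece $v$ by
edits of the channel. If both ends of the block are clean, so do $y_1$ and
$y_2$. Suppose that such a block has at most two edits. If they are in one
trace, the output is $v$. If they are in different traces, the two edited pieces
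have lengths of equal parity, so they are not at distance $1$. The output is
then $v$, unless these two pieces are equal. If the edits are in words
$i\le i'$, equality forces $s[i,i')$ to be constant.

Let $X_1$ count the pairs of edits, in different traces and in words
$i\le i'\le i+3M$, for which $s[i,i')$ is constant. Call an edit \emph{crowded}
if two other edits, in any traces, lie within $3M$ words of it, and let $X_2$
count the crowded edits. Then
\[
 \E X_1=O\Big(np^2\sum_{g\ge0}2^{-g}\Big)=O(p^2n),\qquad
 \E X_2=O(np^3M^2)=O(p^2n).
\]
Let $X_3$ count the grid points $a$ for which $u(a)$ is not aligned. The windows
of the other grid points are disjoint, so at most $X_2+X_3$ grid points are not
clean.

Since $|y_0|\le2M$, if $y_0$ has at least three edits then all of them are
crowded, and otherwise $|v|\le2M+2$. Hence a block with clean ends and at least
three edits contains a crowded edit. The number of blocks with a wrong output is
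therefore $O(X_1+X_2+X_3)$. The output is always within distance $2$ of $y_0$,
so its error is at most $4$ plus the number of crowded edits in $y_0$. Adding
the two omitted ends of $s$,
\[
 \ED(s,\hat s)=O(X_1+X_2+X_3+M+\log n).
\]

Each of $X_1,X_2$ is a sum of $n$ variables with dependence range $O(M)$ and
fourth moments at most $\poly(M)$. By the fourth moment bound, each is $O(p^2n)$
except with probability $\poly(1/p)/n^2$. As in~\eqref{eq:conc}, at most $2p^4n$
positions are not aligned, except with probability $n^{-2}$. Cauchy--Schwarz, as
in Claim~\ref{clm:join}, then gives $X_3=O(p^2n)$. For $n\ge p^{-C}$ we also
have $M+\log n\le p^2n$, and the total failure probability is at most $n^{-1}$.
\end{proof}

\paragraph{The converse reduction.}
It remains to show that short worst-case strings really are an obstacle.

\begin{proof}[Proof of Theorem~\ref{thm:equiv}(b)]
Let $v\ne v'$ attain $d(\ell')$, with $|v|\le|v'|$. Choose a symbol $a$, taking
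$a\ne v'_{|v|+1}$ if $v$ is a prefix of $v'$. Then $x=vav'$ and $x'=v'av$ are
distinct strings of the same length $k\le2\ell'+1$, and
$\TV(R(x),R(x'))\le2d(\ell')$. With at most $1/(4d(\ell'))$ traces, the two
joint laws are at distance at most $\frac12$. So they can be written as mixtures
that give weight $\frac12$ to a common law.

Cut $s$ into blocks of length $k$, and generate the traces block by block. Call
a block \emph{hidden} if it equals $x$ or $x'$ and its traces are drawn from the
common law. Blocks are hidden independently, with probability
$2^{-k}\ge\sqrt\epsilon/2$. For small $\epsilon$, at least
$\sqrt\epsilon\,n/(8k)$ blocks are hidden with probability at least $\frac34$.

Reveal all traces of all blocks, the set of hidden blocks, and all symbols
outside them. The hidden blocks remain independent and uniform on $\{x,x'\}$.
Only $2^{O(\epsilon\log(1/\epsilon)n)}$ strings of length $n$ are within
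distance $\epsilon n$ of any given output. The success probability is thus at
most $\frac14+2^{O(\epsilon\log(1/\epsilon)n)-\sqrt\epsilon n/(8k)}\le\frac12$.
\end{proof}

\section{Conclusion}

The number of traces needed to approximate a random string within $\epsilon n$
is governed by $d(\Theta(\log(1/\epsilon)))$, and it is at most
$\exp((\log\log(1/\epsilon))^{2+o(1)})$.

The lower bound stated in~\cite{OAIb} limits further improvement. It implies
$d(n)\le n^{-\Omega(\log\log n)}$ for the deletion channel with any fixed
$\delta>0$. The same then holds for $R_{\delta,\iota}$, which is obtained from
that channel by replacing each surviving symbol with its word, conditioned to be
nonempty. Given that bound, Theorem~\ref{thm:equiv}(b) shows that
$(\log(1/\epsilon))^{\Omega(\log\log\log(1/\epsilon))}$ traces are necessary, so
no polynomial in $\log(1/\epsilon)$ suffices.

We do not know whether the exponent $2$ in Theorems~\ref{thm:main}
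and~\ref{thm:worst} can be lowered to $1$. We also leave open the separate
question from~\cite{CDK} of whether the median of many traces converges to $s$.

\appendix

\section{Proof of Lemma~\ref{lem:test}}\label{app:test}

We first build a test of constant size from block sums, in the spirit
of~\cite{HPPZ,CP}, and then amplify it.

\begin{proof}[Proof of Lemma~\ref{lem:test}]
Let $\lambda$ be a large integer, $\ell=\lambda^4$, and
$\theta=\kappa^2/(4\mu)\in[c,\frac14]$. Cut two strings of length $\ell$ into
$\lambda$ blocks of length $\lambda^3$, with sums $S_b$ and $S'_b$. Call the
strings \emph{similar} if $T:=\sum_bS_bS'_b\ge\theta\ell$. For independent
uniform strings,
\[
 \E e^{\theta S_bS'_b/\lambda^3}\le\E e^{\theta^2S_b^2/(2\lambda^3)}
 \le(1-\theta^2)^{-1/2}.
\]
So they are similar with probability at most
$(e^{-\theta^2}(1-\theta^2)^{-1/2})^\lambda\le e^{-\theta^2\lambda/3}$.

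Now take two traces of a uniform string of length $\ell'=\lceil2\ell/\mu\rceil$.
The following statements hold with probability $1-o(1)$ as $\lambda\to\infty$,
uniformly in $p\le p_0$. By Kolmogorov's inequality, the image of every prefix
$[1,i]$ has length within $\lambda^{5/2}$ of $\mu i$, in both traces. By
Chebyshev's inequality, $(1-o(1))\kappa^2\ell/\mu$ of the first $\ell/\mu$
symbols are kept in both. All but $O(\lambda^{7/2})$ of these then land in
blocks with the same index.

Condition on such a pattern of edits. For the two prefixes of length $\ell$, the
sum $T$ has mean at least $2\theta\ell$. It has $\lambda^7$ terms, and each
product of two distinct independent symbols appears at most twice. Its variance
is thus at most $2\lambda^7=o(\ell^2)$. Fix $\lambda=\lambda(p_0)$ so large that
the two prefixes exist and are similar with probability at least $0.9$, and that
$(10e\ell)^2e^{-\theta^2\lambda/3}\le e^{-1}$.

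Let $q=\lceil L/(10\ell)\rceil$. Two strings of length $L$ pass the test if each
has $q$ disjoint substrings of length $\ell$ such that, from left to right,
corresponding substrings are similar. Dynamic programming decides this in time
$O(L^2)$. Independent uniform strings pass with probability at most
$\binom Lq^2e^{-\theta^2\lambda q/3}\le e^{-q}$.

Property (i) fails with probability at most $(m+1)e^{-cL}$, by a Chernoff bound
and a union bound over $O(L^2)$ intervals per trace. For (ii), fix $j$ and let
$\mu u\ge5L$. Take $\lfloor L/(2\mu\ell')\rfloor\ge L/(5\ell)$ consecutive
source intervals of length $\ell'$, ending at $u-1$. Except with probability
$e^{-cL}$, at least $q$ of them have images in $s_0$ and $s_j$ with similar
prefixes. Under (i), all these images lie inside $s_0(a-L,a]$ and
$s_j(e_j(u)-L,e_j(u)]$. So $e_j(u)$ $L$-matches $a$.

Finally, condition on a pattern of edits that satisfies (i). The string
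$s_0(a-L,a]$ comes from words with indices in $(u-1.5L/\mu,u]$. The words of
$s_j$ with these indices lie in $(e_j(u)-2L,e_j(u)]$. If $|\tau-e_j(u)|\ge2L$,
the two tested strings therefore share no source symbol, and they are
independent and uniform. A union bound over $j$ and the $O(L^2)$ pairs
$(a,\tau)$ completes the proof.
\end{proof}

\end{document}
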